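# Membership problems for hyperbolic mapping tori and two-generator one-relator groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic mapping torus of an injective endomorphism of a non-trivial finitely generated free group contains a fixed finitely generated submonoid in which membership is undecidable. The main case is that of a fully irreducible automorphism. Together with recent structure theorems, this shows that a hyperbolic one-relator group with decidable submonoid membership problem is locally quasiconvex. It also shows that, among torsion-free two-generator one-relator groups without Baumslag–Solitar subgroups, only the free ones have decidable submonoid membership problem. We simulate counter machines using a turn of the attracting tree that no leaf crosses. We then prove that some finite index subgroup always has a fibration with such a turn.

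## 1. Introduction and summary of results

The submonoid membership problem asks whether a given element of a group is a product of elements from a given finite list. It is decidable in free groups, by a theorem of Benois. Lohrey and Steinberg [LS] proved it undecidable in the right-angled Artin group $A(P_4)$, and Gray [Gr] embedded $A(P_4)$ in a one-relator group. Foniqi, Gray and Nyberg-Brodda [FGN] did the same with a positive relator. They then posed the problem of classifying the one-relation monoids, and so in particular the positive one-relator groups, for which the problem is decidable.

Groups containing $A(P_4)$ are not hyperbolic, and Problem 20.68 of the Kourovka Notebook asks what happens for hyperbolic one-relator groups (see [LN]). Our main result shows that, in a large class of hyperbolic groups, undecidability has no exceptions. By a *mapping torus* we mean an ascending HNN extension of a non-trivial finitely generated free group. This includes every group $F_n\rtimes\mathbb Z$.

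**Theorem 1.1.** *Every hyperbolic mapping torus contains a fixed finitely generated submonoid in which membership is undecidable.*

**Corollary 1.2.**

1. *Let $G=\langle a,b\mid w=1\rangle$, where $w\ne1$ is neither primitive nor a proper power. If $G$ has no Baumslag–Solitar subgroup, then its submonoid membership problem is undecidable.*
2. *A hyperbolic one-relator group with decidable submonoid membership problem is locally quasiconvex.*

Theorem 1.1 relies only on published results. Corollary 1.2 also uses the preprints [O1, O2, Li].

Theorem 1.1 reduces to the case of an irreducible automorphism. The group then acts on an $\mathbb R$-tree, the attracting tree of the automorphism. We call this tree *complete* if every turn in it is crossed by the image of an edge of a train track. A turn that is not crossed can be recognised by a finite automaton at any depth in the mapping torus. In Section 4 we use such a turn to simulate a counter machine whose counter is the depth.

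A complete tree offers no such marker, and passing to a power or a finite cover does not change the tree. The main work is therefore to change the fibration.

**Theorem 1.3.** *Let $G$ be a hyperbolic mapping torus of an irreducible automorphism. Then some finite index subgroup of $G$ has a fibration whose attracting tree is not complete.*

We prove this in Sections 5 and 6, by reversing a suitable family of periodic orbits of the suspension semiflow.

Several ingredients are borrowed. Storing two counters in one exponent is Minsky's idea [Mi], and it is used in [LS]. Encoding the states of an automaton by conjugation also follows [LS]. That nearby characters remain positive on the semiflow is basic in [DKL]. The bookkeeping in Section 6 is that of Forman's combinatorial vector fields [Fo].

We do not solve the full classification problem of [FGN]. Our method says nothing about locally quasiconvex groups.

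## 2. Preliminaries

### Membership problems

A subset of a group is *rational* if it is the set of labels of the successful paths in a finite automaton whose transitions are labelled by group elements. Rational sets are closed under finite unions, products, Kleene star, and intersection with cosets of finite index subgroups. A submonoid with undecidable membership in a finitely generated subgroup also has undecidable membership in the whole group.

### Hyperbolic groups

We use standard facts about quasigeodesics, projections and boundaries without comment. We write $\Lambda(S)$ for the limit set of $S$, and $g^{\pm\infty}$ for the fixed points of $g\ne1$. In a torsion-free hyperbolic group, boundary points have cyclic stabilisers, and two axes with one common endpoint have both endpoints in common.

### Fibrations

A *fibration* is an epimorphism onto $\mathbb Z$ with finitely generated kernel. In a coherent group of cohomological dimension two the kernel is free [Bi]. Mapping tori have dimension two, are coherent [FH], and have $b_1^{(2)}=0$ [Lü]. We need three further results.

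**(F1)** A hyperbolic mapping torus of an irreducible endomorphism acts freely and cocompactly on a CAT(0) cube complex [HW], so it is virtually compact special [Ag]. Its quasiconvex subgroups are therefore separable, and those lying in a compact special finite index subgroup are virtual retracts [HaW].

**(F2)** Suppose $G$ is virtually compact special with $b_1^{(2)}(G)=0$, and let $\psi$ be a non-zero real character of a finite index subgroup. On some further finite index subgroup, $\psi$ is a limit of positive multiples of fibrations. This is [Ki, Theorem 5.2] combined with Sikorav's criterion.

**(F3)** If a mapping torus of an irreducible endomorphism is hyperbolic, then every fibration of every finite index subgroup has irreducible monodromy [Mu1].

**Lemma 2.1.** *Every hyperbolic mapping torus contains a hyperbolic mapping torus of an irreducible automorphism.*

*Proof.* Among the subgroups that are mapping tori, choose one whose free group has least rank. Its endomorphism is irreducible, since a periodic proper free factor would give a smaller one. It is hyperbolic, being a finitely presented subgroup of a two-dimensional hyperbolic group [Ge]. Now apply (F1)–(F3). ∎

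In Sections 3–6, $G$ is a hyperbolic mapping torus of an irreducible automorphism, with fibration $\phi$.

## 3. The attracting tree

Represent the monodromy by an irreducible train track map $f\colon\Gamma\to\Gamma$ that stretches every edge by $\lambda>1$ [BH]. Subdivide $\Gamma$ so that the endpoints of the finitely many periodic indivisible Nielsen paths are vertices.

The universal cover $X$ of the mapping torus of $f$ contains trees $\Gamma_k$ for $k\in\mathbb Z$, with maps $f\colon\Gamma_k\to\Gamma_{k+1}$. We picture the *level* $k$ as increasing downwards. An element $g$ shifts levels by $\phi(g)$. An *edge* always means an edge of some $\Gamma_k$, and the other 1-cells are *vertical*. The 2-cell below an edge $e$ is bounded by $e$, two vertical 1-cells, and the path $f(e)$. The edges of $f(e)$ are the *children* of $e$.

We measure distances in the graph $Y$ whose vertices are the edges, two being adjacent if they share a vertex or a 2-cell. This graph is quasi-isometric to $G$. A *chain* is a sequence of edges, each a child of the previous one. Chains are geodesics, and two edges are joined by at most one chain.

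A *flow line* is a forward $f$-orbit. A *periodic line* is a bi-infinite orbit with non-trivial stabiliser. It is *regular* if it contains no vertex, and we then identify it with the chain that carries it. There are finitely many $G$-orbits of non-regular periodic lines and infinitely many of regular lines. By irreducibility, every finite chain lies in a regular line.

Define the distance between $x,y\in\bigcup\Gamma_k$ as $\lim_k\lambda^{-k}d_{\Gamma_k}(x_k,y_k)$, where $x_k,y_k$ are the points of their flow lines at level $k$. The metric quotient is an $\mathbb R$-tree $T$, the *attracting tree* [GJLL]. An element $g$ acts on $T$ by a homothety of ratio $\lambda^{-\phi(g)}$. We say that a point of $X$ lies *over* its image in $T$.

Legal paths embed in $T$. In particular, an edge $e$ of level $k$ maps to an arc $I(e)$ of length comparable to $\lambda^{-k}$. Every arc of $T$ is covered by finitely many such intervals. We use three standard properties.

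**(T1)** Two points have the same image if and only if their flow lines stay a bounded distance apart. This follows from bounded cancellation. Endpoints of flow lines thus define an equivariant injection $\iota\colon T\to\partial G$, which is continuous on arcs and has dense image. The level tends to $+\infty$ along any ray ending in $\iota(T)$. Hence point stabilisers in $T$ are cyclic, and a non-trivial element fixes at most one point.

**(T2)** The arc between the images of two vertices is a concatenation of finitely many intervals $I(e)$. Indeed, some iterate of any edge path splits into legal paths and periodic Nielsen paths [BFH, Lemmas 4.2.5 and 4.2.6].

**(T3)** If $g\neq1$ fixes $v\in T$, then every flow line over $v$ is eventually periodic, together with any edge germ carried along it. This holds because the flow line stays near the axis of $g$ and each edge has at most one point over $v$. In particular, every direction at $v$ is fixed by a power of $g$.

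Here a *direction* at $v$ is a component of $T\setminus\{v\}$. A *turn* is a pair of distinct directions at one point. It is *taken* if some $I(e)$ passes through it, and $T$ is *complete* if every turn is taken. By (T2), an arc passes through only finitely many untaken turns. Each of them is based at the image of a vertex, and such a point has non-trivial stabiliser.

**Lemma 3.1.** *For a direction $d$, the open set $O(d)=\partial G\setminus\overline{\iota(T\setminus d)}$ satisfies $\iota^{-1}(O(d))=d$. If $N$ is an infinite normal subgroup of a finite index subgroup and $d,d'$ are directions, then $\gamma(T\setminus d)\subset d'$ for some $\gamma\in N$.*

*Proof.* Let $v$ be the base of $d$. The points over $v$ form a union of flow lines with a common endpoint, so they form a quasiconvex set. A path in the 1-skeleton can leave the set $S$ of points over $T\setminus d$ only through a point over $v$. Thus $S$ is quasiconvex too.

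If $\iota(w)\in\Lambda(S)$, a flow line over $w$ stays near $S$. So $w$ is within $O(\lambda^{-k})$ of the closed set $T\setminus d$ for every $k$, and $w\notin d$. This proves the first claim.

Since $\Lambda(N)=\partial G$, some element of $N$ has its repelling point in $O(d)$ and its attracting point in $O(d')$. Take $\gamma$ to be a high power of it. ∎

**Lemma 3.2.** *For each $\varepsilon>0$ there is $D$ such that edges $e,e'$ of level $k$ with $|I(e)\cap I(e')|\ge\varepsilon\lambda^{-k}$ are within distance $D$.*

*Proof.* Let $v,w$ be the ends of the intersection. The flow lines from $e$ over $v$ and $w$ diverge at a rate depending only on $\varepsilon$. So $e$ is near a geodesic from $\iota(v)$ to $\iota(w)$. That geodesic is near the union of the two corresponding flow lines from $e'$. Comparing levels shows that $e$ is near $e'$. ∎

**Lemma 3.3.** *Suppose $T$ is complete. Then distinct periodic lines have no common endpoint. Moreover, the following hold for a regular line $\ell$ over $p\in T$.*

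- *(a) Every flow line over $p$ eventually runs along $\ell$. Thus $p$ has exactly two directions and is not the image of a vertex.*
- *(b) For each $D$, every sufficiently long chain in the $D$-neighbourhood of $\ell$ contains an edge of $\ell$.*
- *(c) A bi-infinite chain whose intervals all contain $p$ is determined by its upper endpoint.*

*Proof.* Suppose two periodic lines with the same endpoints meet $\Gamma_0$ in $x\ne y$. They lie over one point $v$. Every point is interior to a legal path, so there are at least two periodic germs at each of $x$ and $y$. Choose one at each point that does not point along $[x,y]$. Iterating these germs gives legal rays $r_x,r_y\subset\Gamma_0$ such that $r_x\cup[x,y]\cup r_y$ is a geodesic. Their images are rays from $v$ invariant under some $g\ne1$.

Two $g$-invariant rays from $v$ in the same direction coincide. By Lemma 3.2, legal rays of $\Gamma_0$ with the same image are asymptotic. Hence $r_x$ and $r_y$ define a turn at $v$. This turn is taken, so (T3) gives a legal line in $\Gamma_0$ with the same image as $r_x\cup r_y$. That line has the ends of $r_x$ and $r_y$, so it contains $[x,y]$. Thus $[x,y]$ is legal, which is impossible since $x$ and $y$ have the same image.

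Part (a) now follows from (T3).

For (b), a long enough chain near $\ell$ contains edges $e$ and $ge$ with $1\neq g\in\operatorname{Stab}(\ell)$. The translates of the piece between them carry a periodic line parallel to $\ell$. This line must be $\ell$.

For (c), two different chains of this kind with the same upper endpoint are close but unequal at all sufficiently high levels. Some pair of corresponding edges $e\neq e'$ therefore recurs up to translation. This gives two periodic chains carrying the same periodic line. So $e$ and $e'$ share a vertex, at which they form a legal turn. Then $I(e)\cap I(e')$ is the image of that vertex, contrary to (a). ∎

## 4. Undecidability from an untaken turn

This section is devoted to the following result.

**Theorem 4.1.** *If $T$ is not complete, then $G$ contains a finitely generated submonoid in which membership is undecidable.*

### 4.1. A marked line

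Let $\tau_0=\{d_0^-,d_0^+\}$ be an untaken turn at $v_0$. By Lemma 3.1, choose $u\in G$ with $u(T\setminus d_0^-)\subset d_0^+$. Write $\tau_1,d_1^\pm,v_1$ for the $u$-translates of $\tau_0,d_0^\pm,v_0$.

Choose $s_0$ fixing $v_0$ and $d_0^\pm$, with $\phi(s_0)>0$, and put $s_1=us_0u^{-1}$. After $s_0$ is replaced by a power, $s_0$ and $s_1$ freely generate a quasiconvex subgroup. By (F1) we may assume it is a retract of a finite index subgroup $G'$. So there is a homomorphism $\alpha=(\alpha_0,\alpha_1)\colon G'\to\mathbb Q^2$ with
$$\alpha_i(s_j)=\delta_{ij},\qquad \alpha_0+\alpha_1=\phi/\phi(s_0).$$

Choose $z\in\ker\alpha$ with $z(T\setminus d_0^-)\subset d_1^+$. The $\langle z\rangle$-translates of $[v_0,v_1]$ and $[v_1,zv_0]$ form a line $A\subset T$ that passes through $\tau_0$ and $\tau_1$.

The untaken turns on $A$ form finitely many $\langle z\rangle$-orbits, and $\alpha_{1-i}$ vanishes on the stabiliser of $v_i$. Hence the sets
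$$B_i=\{\alpha_{1-i}(\gamma):\gamma\in G',\ A\text{ passes through }\gamma\tau_i\}$$
are finite. Take integers $M$ and $t$ with $B_i\cap M\mathbb Z=\{0\}$ for both $i$, and with $t\notin B_0+M\mathbb Z$. Put $G''=\alpha^{-1}(M\mathbb Z^2)$.

Call the $G''$-translates of $s_1^t\tau_0$ *forbidden* turns. None of them lies on $A$. Moreover,
$$\gamma\in G''\text{ and }A\text{ passes through }\gamma\tau_i\quad\Longrightarrow\quad\alpha_{1-i}(\gamma)=0.\tag{1}$$
From now on we replace $s_i$ by $s_i^M$ and $\alpha$ by $\alpha/M$, so that $\alpha(G'')=\mathbb Z^2$.

For $i\in\{0,1\}$, a *passage of type $i$* is an element $\gamma\in G''$ such that the arc $[v_i,\gamma v_{1-i}]$ leaves through $d_i^+$, arrives through $\gamma d_{1-i}^-$, and has no forbidden turn. For example, $g_0=1$ and $g_1=z$ are passages of types $0$ and $1$.

**Lemma 4.2.** *There is $k$ with the following property. Let $a,b\ge k$ be integers with $|a-b|\le1$, and put $\psi=a\alpha_0+b\alpha_1$. Then there is a rational set $P_i(a,b)\subset\ker\psi$ of passages of type $i$ that contains every element $s_i^{-n}g_is_{1-i}^{n'}\in\ker\psi$ with $n,n'\ge0$.*

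*Proof.* Extend $\alpha_0$ to an equivariant Lipschitz function on the vertices of $X$, and extend $\phi$ by the level. This extends $\psi=b(\alpha_0+\alpha_1)+(a-b)\alpha_0$. For large $k$, the function $\psi$ increases by at least $1$ from any top vertex of a 2-cell to any bottom vertex. We evaluate $\psi$ on an oriented edge at its initial vertex. Fix a base point $o$.

For a constant $D$, form a directed graph on the oriented edges with $|\psi|\le D$. Draw an arrow from $e$ to $e'$ if they are within distance $D$ and $I(e)$ followed by $I(e')$ is an arc with no forbidden turn. The group $\ker\psi$ acts freely on this graph with finite quotient.

Among the edges within $D$ of $o$, call $e$ *initial* if $I(e)$ starts at $v_i$ in the direction $d_i^+$. Call it *final* if $I(e)$ ends at $v_{1-i}$, arriving through $d_{1-i}^-$. Let $P_i(a,b)$ consist of the $\gamma\in\ker\psi$ for which some directed path runs from an initial edge to the $\gamma$-translate of a final edge. This set is rational. It consists of passages, because a locally injective path in a tree is an arc.

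Now let $s_i^{-n}g_is_{1-i}^{n'}\in\ker\psi$, and put $h=\psi(s_i^n)\ge0$. By (T2), write $[v_i,g_iv_{1-i}]$ as a concatenation of intervals of edges. Repeatedly replace any edge with $\psi<h$ by its children. The process ends with all values of $\psi$ in $[h,h+C]$, where $C$ is independent of $n$.

The vertices over any one point of $T$ lie uniformly close to a periodic line, along which $\psi$ increases linearly. So consecutive edges of the new concatenation are uniformly close. For the same reason, the first is close to $s_i^no$ and the last is close to $g_is_{1-i}^{n'}o$. Translating by $s_i^{-n}$ gives the required directed path, for some $D$ independent of $n$. ∎

### 4.2. The counter machine

Fix a two-counter machine that halts only with empty counters, and for which halting on input $(j,0)$ is undecidable [Mi]. Store the counters $(x,y)$ as $n=k2^x3^y$. Zero tests then become congruence conditions on $n$.

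To multiply $n$ by $c\in\{2,3\}$, multiply it successively by $(j+1)/j$ for $j=k,\dots,ck-1$. To divide, reverse these steps. We obtain a finite program with instructions of the form

> in state $q$, if $n\in C$, replace $n$ by $an/b$ and go to state $q'$.

Here $C$ is a residue class, possibly all of $\mathbb Z$, and $a,b\ge k$ satisfy $|a-b|\le1$. From an input $n=k2^j$, all values reached are positive integers. It is undecidable whether the program halts with value $k$.

Label each instruction by the rational set
$$\{\gamma\in P_0(a,b):-\alpha_0(\gamma)\in C\}\cdot P_1(k,k).$$
Let $R_0$ be the rational set read from the initial state to the halting state, and put $R=R_0\,s_0^{-k}\{z^{-1}\}^*$.

**Lemma 4.3.** *For $n=k2^j$, the program halts on $n$ if and only if $s_0^{-n}\in R$.*

*Proof.* Suppose $n=n_0,\dots,n_r=k$ is a halting run. Then $R_0$ contains
$$\prod_{i=0}^{r-1}(s_0^{-n_i}s_1^{n_{i+1}})(s_1^{-n_{i+1}}zs_0^{n_{i+1}})=s_0^{-n}z^rs_0^k,$$
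so $s_0^{-n}\in R$.

Conversely, suppose $s_0^nx_1\cdots x_{2r}=z^ms_0^k$, where the $x_i$ are the passages read along a successful path. Put $\gamma_i=s_0^nx_1\cdots x_i$. The translated arcs of the passages meet in the turns $\gamma_i\tau_{i\bmod2}$. They therefore concatenate to an arc, which must be $[v_0,z^mv_0]\subset A$.

By (1), we can write $\alpha(\gamma_{2i})=(n_i,0)$ and $\alpha(\gamma_{2i+1})=(0,n_i')$, with $n_0=n$ and $n_r=k$. The conditions on $x_{2i+1}$ and $x_{2i+2}$ say that $n_i\in C$, that $an_i=bn_i'$, and that $n_{i+1}=n_i'$. So $(n_i)$ is a halting run. ∎

### 4.3. Removing the states

For $\gamma\in G''$, let $\rho(\gamma)$ be the number of forbidden turns on $[v_0,\gamma v_0]$. Then $\rho(\gamma^{-1})=\rho(\gamma)$ and $\rho(\gamma\gamma')\le\rho(\gamma)+\rho(\gamma')+1$. Also $\rho\le1$ on $R$, and $\rho=0$ on $\langle s_0\rangle$.

**Lemma 4.4.** *For every $c$ there is a non-empty open set $O\subset\partial G$ such that $O\cap xO=\varnothing$ whenever $1\ne x\in G''$ and $\rho(x)\le c$.*

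*Proof.* Lemma 3.1 gives a periodic line in $T$ through infinitely many forbidden turns. So there is an arc $J=[v_0,y]$ with at least $c+3$ of them. Let $d$ be a direction at $y$ that does not contain $v_0$.

Suppose that $\rho(x)\le c$ and that $O(d)$ meets $xO(d)$. Then there is a point $w\in d\cap xd$. The arcs $[v_0,w]$ and $[xv_0,w]$ merge after at most $c$ forbidden turns each, so $J$ and $xJ$ share two forbidden turns. An element is determined by its effect on two points of $T$. Hence only finitely many $x$ arise in this way.

Take $O$ to be a small neighbourhood of a point of $O(d)$ that is fixed by none of the non-trivial ones. ∎

*Proof of Theorem 4.1.* Take an automaton for $R$ with labels in $G''$, initial state $0$ and final state $1$, in which every state lies on a successful path. Then $\rho$ is bounded on the labels of all paths. Choose $c$ bounding $\rho$ on these labels and on all products $x^{-1}s_0^{-n}x'^{-1}$, where $x,x'$ are path labels. Let $O$ be given by Lemma 4.4.

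Choose a non-empty open set $O'\subsetneq O$. Choose a Schottky subgroup with basis $\{h_q\}$, indexed by the states, whose non-trivial elements map $\partial G\setminus O'$ into $O'$. Let $S$ be the submonoid generated by the elements $h_q^{-1}\gamma h_{q'}$, one for each transition from $q$ to $q'$ with label $\gamma$. We claim that
$$h_0^{-1}s_0^{-n}h_1\in S\iff s_0^{-n}\in R.$$

The implication from right to left is clear. For the other, write
$$h_0^{-1}s_0^{-n}h_1=\prod_{i=1}^r h_{q_i}^{-1}x_ih_{q_i'},$$
where $x_i$ labels a path from $q_i$ to $q_i'$ and $r$ is minimal. Then $q_i'\ne q_{i+1}$, and no factor is trivial. We must show that $r=1$, $q_1=0$ and $q_1'=1$.

Suppose not. Multiply by $h_0$ on the left and by $h_1^{-1}$ on the right. Move $x_1$ to the left-hand side if $q_1=0$, and do the same with $x_r$ if $q_r'=1$. The left-hand side is now an element $y$ with $\rho(y)\le c$.

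Delete the trivial $x_i$ on the right-hand side. What remains alternates between non-trivial Schottky elements and non-trivial $x_i$, beginning and ending with the former. So $y$ maps $\partial G\setminus O'$ into $O'$. In particular $y\ne1$ and $yO\cap O\ne\varnothing$, contradicting Lemma 4.4.

This proves the claim, and Lemma 4.3 completes the proof. ∎

## 5. The branches of a periodic leaf

Let $X^-$, $T^-$ and $\iota^-$ be the objects of Section 3 for the fibration $-\phi$. If $T$ or $T^-$ is not complete, then Theorem 1.3 holds. **In Sections 5 and 6 we assume that both are complete.** Note that $\iota(T)$ and $\iota^-(T^-)$ are disjoint, since the level tends to opposite limits along the corresponding rays.

**Lemma 5.1.** *Some regular line of $X$ has its upper endpoint outside $\iota^-(T^-)$.*

*Proof.* Suppose not. By (T3), every regular line of $X$ is then parallel to a periodic line of $X^-$, at uniformly bounded distance. Every bi-infinite chain of $X$ is a limit of regular lines. So it too is uniformly close to a bi-infinite chain of $X^-$.

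There are infinitely many orbits of regular lines, and no two regular lines are parallel. Hence some regular line $\ell$ is parallel to a *regular* line of $X^-$, lying over $p^-\in T^-$, say.

Fix an edge $e$ of $\ell$. For each $w\in I(e)$, there is a chain that follows $\ell$ down to $e$ and then converges to $\iota(w)$. Its partner in $X^-$ passes near $e$, has $p^-$ in all its intervals, and has upper endpoint $\iota(w)$.

The chains of $X^-$ with the first two properties form a compact totally disconnected space. By Lemma 3.3(c), taking upper endpoints embeds this space in $\partial G$. But the image contains the arc $\iota(I(e))$, a contradiction. ∎

Fix such a line $\ell_0$, lying over $p\in T$, and let $d^\pm$ be the two directions at $p$. Choose $s$ preserving $\ell_0$ and both directions, with $\phi(s)>0$. The union $L$ of the intervals of the edges of $\ell_0$ is an $s$-invariant line in $T$.

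A *branch* is a component of $T\setminus L$. No branch is attached at $p$, so $\langle s\rangle$ acts freely on the branches. In the *branch graph*, two branches are adjacent if some $I(e)$ meets both.

**Lemma 5.2.** *The branch graph is connected.*

*Proof.* Let $\Pi$ be the set of descendants of edges of $\ell_0$. It is quasiconvex, and $\Lambda(\Pi)=\{s^{-\infty}\}\cup\iota(L)$. At each level, the intervals of its edges tile $L$.

By completeness and cocompactness, there is $\varepsilon>0$ with the following property. If two edges of level $k$ share a vertex, then some nearby edge has an interval overlapping each of theirs in length at least $\varepsilon\lambda^{-k}$.

If an edge $e$ of level $k$ is far from $\Pi$, Lemma 3.2 shows that $|I(e)\cap L|<\varepsilon\lambda^{-k}$. So $I(e)$ meets one branch or two adjacent branches, and it determines a component of the branch graph. By the choice of $\varepsilon$, neighbouring edges far from $\Pi$ determine the same component.

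We obtain a locally constant function on $\partial G\setminus\Lambda(\Pi)$. For $w$ in a branch $B$, its value at $\iota(w)$ is the component of $B$. By the choice of $\ell_0$, the domain contains the dense connected set $\iota^-(T^-)$. So the function is constant. ∎

If $p\in I(e)$, let $k(e)$ be the level at which the flow line from $e$ over $p$ joins $\ell_0$.

**Lemma 5.3.** *There are a constant $C$ and a finite union $V\subset T\setminus L$ of $\langle s\rangle$-orbits with the following property. If $p\in I(e)$ and $e\notin\ell_0$, then every point of $I(e)$ at distance $C\lambda^{-k(e)}$ from $p$ lies in $V$.*

*Proof.* For fixed $C$, the arc $J$ from $p$ to such a point is covered by a path of bounded length at level $k(e)$ that passes through $\ell_0$. So these points form finitely many $\langle s\rangle$-orbits. It remains to show that $J\not\subset L$ when $C$ is large.

Suppose $J\subset L$. Choose $c$ so that all intervals of level $i$ have length at most $c\lambda^{-i}$. Consider any level $i<k(e)$ with $c\lambda^{-i}\le|J|$. The initial part of $J$ of length $c\lambda^{-i}$ is covered by boundedly many consecutive descendants of $e$ at level $i$. It is also covered by boundedly many consecutive edges of $\Pi$ at that level.

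By Lemma 3.2, the chain from $e$ to $\ell_0$ is uniformly close to $\ell_0$ at all these levels. Their number tends to infinity with $C$, contrary to Lemma 3.3(b). ∎

**Construction 5.4.** Consider the quotient of the branch graph by $\langle s\rangle$. By Lemma 5.2, it is connected and has an embedded cycle that does not lift to a cycle. Attach finite trees to this cycle so as to include every branch that meets $V$. Orient the trees towards the cycle, and orient the cycle so that it represents a positive power of $s$.

Lifting gives an $s$-invariant set $\mathcal B$ of branches and an equivariant successor map $\sigma\colon\mathcal B\to\mathcal B$ with no periodic points. Choose edges $e_B$, equivariantly, such that $I(e_B)$ meets $B$ and $\sigma B$.

In each $B\in\mathcal B$, take an initial segment so short that:

- it lies in the interior of $I(e_B)$;
- it lies in the interior of $I(e_{B'})$ for each of the finitely many $B'$ with $\sigma B'=B$;
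- its points separate the finite set $V\cap B$ from $L$.

Take a chain from $e_B$ to a descendant whose interval lies in this segment, and extend it to a regular line $\ell_B$. The point $q_B\in B$ over which $\ell_B$ lies is called a *cut point*. Make these choices equivariantly, and put $\mathcal L_0=\{\ell_B:B\in\mathcal B\}$.

An arc meets at most two branches. So the only cut points in the intervals of $\ell_B$ are $q_B$ and $q_{\sigma B}$. It follows that the lines of $\mathcal L_0$ share no edges with each other or with $\ell_0$. It also follows that the only other line of $\mathcal L_0$ that a chain from $\ell_B$ can reach is $\ell_{\sigma B}$, and that there is exactly one route.

Finally, let $K^\pm$ be the set of $w\in d^\pm$ such that $[p,w]$ contains no cut point. The edges of $\ell_B$ above $e_B$ have no endpoint over $K^+\cup K^-$.

**Lemma 5.5.** *For each $D$ there is $D'$ such that vertices $x^\pm$ over $K^\pm$ that are within distance $D$ of each other are within distance $D'$ of $\ell_0$.*

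*Proof.* Let $m$ be the level of $x^+$, and let $J$ be the arc between the images of $x^-$ and $x^+$. It contains $p$ and no cut point. By completeness, each point of $J$ has a neighbourhood in $J$ that lies in a single $I(e)$.

There are finitely many $G$-orbits of pairs of vertices at distance at most $D$. So there is $\varepsilon=\varepsilon(D)>0$ such that $|J|\ge2\varepsilon\lambda^{-m}$, and such that every subarc of length $\varepsilon\lambda^{-m}$ lies in $I(e)$ for some $e$ uniformly close to $x^+$.

Apply this to a subarc with one end at $p$. By Lemma 5.3 and the choice of cut points, either $e\in\ell_0$ or $\varepsilon\lambda^{-m}<C\lambda^{-k(e)}$. In the second case $k(e)-m$ is bounded above. In both cases $e$ is uniformly close to $\ell_0$. ∎

## 6. Reversing periodic lines

We now prove Theorem 1.3. We construct a fibration for which the lines $\ell_B$ run backwards, and show that $K^+$ and $K^-$ give rise to an untaken turn in its tree.

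### 6.1. Directed paths

Let $\mathcal L$ be a family of regular lines, no two sharing an edge. For each edge $e$ we define a finite set $\operatorname{In}(e)$.

- If $e$ lies on no line of $\mathcal L$, then $\operatorname{In}(e)$ consists of the children of $e$.
- If $e$ follows $e^-$ on a line of $\mathcal L$, then $\operatorname{In}(e)$ consists of $e^-$ and its children other than $e$.

An $\mathbb F_2$-valued 1-cochain $\omega$ that vanishes on vertical cells is a cocycle exactly when
$$\omega(e)=\sum_{e'\in\operatorname{In}(e)}\omega(e')\tag{2}$$
for all $e$. Indeed, these are the equations of the 2-cells, each listed once.

A *directed path* for $\mathcal L$ is a sequence of edges with $e_i\in\operatorname{In}(e_{i+1})$. It descends along the lines of $\mathcal L$ and climbs chains elsewhere.

A *bridge* is a chain from one line of $\mathcal L$ to another with no interior edge on any line of $\mathcal L$. Between two successive lines, a directed path climbs a bridge, except that it lands on the edge following the top of the bridge. The bridges of $\mathcal L_0$ run from $\ell_B$ down to $\ell_{\sigma B}$. Let $Z$ be their union with $\ell_0$. It lies in a bounded neighbourhood of $\ell_0$.

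**Lemma 6.1.** *The directed paths for $\mathcal L_0$ are uniform quasigeodesics.*

*Proof.* Such a path has at most five pieces: a climb, a descent along a line, the part from its first bridge to its last, another descent, and another climb.

Modulo $\langle s\rangle$, the middle piece runs in a finite graph. It follows $\sigma$ backwards, so the cycles of this graph represent negative powers of $s$. Hence the middle piece is a uniform quasigeodesic moving upwards near $\ell_0$.

Two ascending pieces, or two descending pieces, cannot fellow-travel for long in opposite directions. By Lemma 3.3(b), an ascending piece cannot fellow-travel for long with a descending one. Tree approximation now gives the result. ∎

Call a family $\mathcal L\supset\mathcal L_0$ *$R$-sparse* if it satisfies two conditions.

- Every line of $\mathcal L$ that comes within $R$ of $\ell_0$ belongs to $\mathcal L_0$.
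- For every ball of radius $R$, the lines of $\mathcal L$ meeting it all belong to one translate $\gamma\mathcal L_0\subset\mathcal L$.

By Lemma 6.1 and the local-to-global principle, there is $\kappa$ such that, for all large $R$, the directed paths of every $R$-sparse family are $\kappa$-quasigeodesics.

### 6.2. A new fibration

**Proposition 6.2.** *For every $R$ there are an $R$-sparse family $\mathcal L$ and a fibration $\phi'$ of a finite index subgroup, such that the level function of $\phi'$ tends to $-\infty$ along every infinite directed path for $\mathcal L$.*

*Proof.* **Step 1: a tree of lines.** Let $\ell_1,\dots,\ell_r$ represent the $\langle s\rangle$-orbits in $\mathcal L_0$. Choose $g_j$ preserving $\ell_j$, with $\phi(g_j)=N>0$ independent of $j$. For $x\in Y$, let $\pi_j(x)$ be the level of a nearest edge of $\ell_j$, chosen $g_j$-equivariantly. Put $U_j=\{x:|\pi_j(x)|\ge a\}$.

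As $a\to\infty$, the set $U_j$ shrinks to the endpoints of $\ell_j$. All our lines have distinct endpoints, and $\langle s\rangle$ acts properly discontinuously away from $s^{\pm\infty}$. So for large $a$ the sets $s^iU_j$ are pairwise disjoint. Moreover, each misses the 1-neighbourhood of $Z$ and all lines of $\mathcal L_0$ other than $s^i\ell_j$.

By (F1), some hyperplane separates the endpoints of $\ell_j$. It gives a half-space $E_j\subset Y$ containing the lower end of $\ell_j$ but not the upper end. Its frontier $W_j$, which we call a *wall*, is quasiconvex and cocompact under $P_j=\operatorname{Stab}(E_j)$. The set $\pi_j(W_j)$ is bounded.

Fix $b$ large compared with the hyperbolicity constant. By Lemma 3.3(b), we may assume that any chain along which $\pi_j$ changes by $b$ has an interior edge on $\ell_j$. Translate $E_j$ by a power of $g_j$, and then replace all the $g_j$ by a common high power, so that
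$$\pi_j(W_j)\subset[a+b,\,N-a-b].$$

Non-zero powers of $g_j$ map both $Y\setminus U_j$ and $W_j$ into $U_j$. By ping-pong, $H=\langle s,g_1,\dots,g_r\rangle$ is free on these generators, and it is quasiconvex for large $N$. Call the translates $h\mathcal L_0$, for $h\in H$, *clusters*. Clusters and lines form a tree under incidence. We regard $hZ$ as attached to $h\mathcal L_0$, and $hW_j$ as attached to $h\ell_j$.

The ping-pong also locates projections. If another line, a wall attached to another line, or a translate of $Z$ is reached from $\ell_j$ through the cluster $g_j^m\mathcal L_0$, then $|\pi_j-mN|<a$ on it. This has three consequences.

1. Lines that are not in a common cluster are far apart when $N$ is large, and any chain between them meets a third line. Thus every bridge of $H\mathcal L_0$ is a bridge of a cluster. Lines outside $\mathcal L_0$ are far from $\ell_0$.
2. The walls $hW_j$ have pairwise disjoint closures in $Y\cup\partial G$, and these closures miss $\Lambda(H)$. A chain joining two of these walls has an interior edge on a line of $H\mathcal L_0$.
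3. Let $\eta(x)$ be the signed number of half-spaces $hE_j$ separating $x$ from a base point on $\ell_0$. Then $\eta=0$ on $Z$, and $\eta(sx)=\eta(x)$ and $\eta(g_jx)=\eta(x)+1$.

**Step 2: a decreasing function on this tree.** The directed paths for $H\mathcal L_0$ that begin and end on lines run in a graph that is finite modulo $H$. They pass between clusters only by descending along lines, which increases $\eta$. So every directed cycle of the quotient has $\eta\ge0$. A cycle with $\eta=0$ stays in one cluster, and then it represents a negative power of $s$.

For large $M$, the function $\psi=\text{level}-M\eta$ therefore decreases around every embedded directed cycle. Hence there are $C,\varepsilon>0$ such that the increment of $\psi$ along any of these paths of length $n$ is at most $C-\varepsilon n$.

**Step 3: a finite index subgroup.** Call the collection of all $H$-translates of the lines, the walls and $Z$ the *base block*. Fix a large constant $R'$.

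By consequence 2, the rest of the base block has bounded projection to $W_j$. So we can repeat the ping-pong, with $H$ in place of $\langle s\rangle$ and the walls in place of the lines (compare [Gi]). By residual finiteness, choose finite index subgroups $P_j'\le P_j$ whose non-trivial elements move every point of $W_j$ very far.

Then $H_1=H*P_1'*\dots*P_r'$ embeds in $G$ as a quasiconvex subgroup. Its translates of the base block are joined along walls in the pattern of a tree. Two objects that are not in a common block have distant projections to an intervening wall, so we may assume they are more than $R'$ apart.

Only finitely many double cosets of $H_1$ carry the union of these blocks to within $R'$ of itself. By separability, some finite index subgroup $G'\ge H_1$ avoids all of them except $H_1$. Among the $G'$-translates of the base block, any two objects within distance $R'$ now lie in a common block. Each line, and each translate of $Z$, lies in exactly one block.

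Put $\mathcal L=G'\mathcal L_0$. By consequence 1, it is $R$-sparse when $N$ and $R'$ are large. Define $\eta$ and $\psi$ as before, now using all the half-spaces $\gamma E_j$ with $\gamma\in G'/P_j'$. Then $\psi$ is equivariant for a character of $G'$, and the estimate of Step 2 still holds within each block.

The remaining stretches of a directed path are its initial and final climbs, and bridges between different blocks. Those bridges have length greater than $R'$. By consequence 2, each remaining stretch meets at most one wall of any block. A stretch of length $n$ therefore meets at most $1+n/R'$ walls, and the increment of $\psi$ along it is at most $-n+Mn/R'+O(M)$.

Take $R'$ much larger than $M$ and $C$. Then $\psi$ decreases at a uniform linear rate along all directed paths, up to an additive constant. This property survives restriction to a finite index subgroup and a small perturbation of the character. So (F2) supplies $\phi'$. ∎

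### 6.3. Two separating sets

**Proposition 6.3.** *If $R$ is large and $\mathcal L$ is $R$-sparse, there are closed sets $\Lambda^\pm\subset\partial G$ and locally constant functions $c^\pm\colon\partial G\setminus\Lambda^\pm\to\mathbb F_2$ such that:*

- *(i) every point of $\Lambda^\pm$ other than $s^{+\infty}$ is the endpoint of an infinite directed path;*
- *(ii) $\Lambda^+\cap\Lambda^-=\{s^{\pm\infty}\}$;*
- *(iii) the pair $(c^+,c^-)$ takes both values $(1,0)$ and $(0,1)$.*

*Proof.* Let $c_0^\pm$ be the indicator function of the vertices over $K^\pm$, and let $\omega_0^\pm$ be its coboundary. This cocycle vanishes on vertical cells. We omit the sign where it plays no role.

Let $\mathcal N$ be a large neighbourhood of $\ell_0$ containing $Z$. Call a directed path *outgoing* if its first edge, and no other, lies in $\mathcal N$. Choose the radius of $\mathcal N$ large in terms of $\kappa$. Then an outgoing path that ends within distance $m$ of $\ell_0$ has length bounded in terms of $m$ alone. The bound holds for $\mathcal L_0$ and for all sufficiently sparse families.

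*Every edge of $\operatorname{supp}\omega_0\setminus\mathcal N$ ends an outgoing path for $\mathcal L_0$.* To see this, use (2) to follow a directed path backwards inside the support. Suppose it never reaches $\mathcal N$. Then it uses no bridge. So it eventually runs up a line $\ell_B$, or down a chain that avoids $\ell_0$ and all lines of $\mathcal L_0$.

The first case is impossible, because $\omega_0$ vanishes on $\ell_B$ above $e_B$. In the second case, each of the nested intervals contains $p$ or a cut point. An interval contains at most three such points, so one point lies in all of them. This contradicts Lemma 3.3(a).

Now define $\omega_{\mathcal L}$ to agree with $\omega_0$ on $\mathcal N$. For $e\notin\mathcal N$, put
$$\omega_{\mathcal L}(e)=\sum\omega_0(e_0),$$
summing over the outgoing paths $e_0,\dots,e$ for $\mathcal L$. The sum is finite, and (2) holds outside $\mathcal N$.

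We claim that $\omega_{\mathcal L_0}=\omega_0$. Their difference vanishes on $\mathcal N$, satisfies (2) elsewhere, and is supported on ends of outgoing paths. If it were non-zero at $e$, following its support backwards would give arbitrarily long outgoing paths ending at $e$. This proves the claim.

Given $m$, it follows that $\omega_{\mathcal L}=\omega_0$ within distance $m$ of $\ell_0$, once $R$ is large enough. For large $m$, equation (2) then holds on $\mathcal N$ as well. Since $X$ is simply connected, $\omega_{\mathcal L}$ is the coboundary of a function $c$ that agrees with $c_0$ near $\ell_0$.

Put $\Sigma=\mathcal N\cup\operatorname{supp}\omega_{\mathcal L}$ and $\Lambda=\Lambda(\Sigma)$. Every edge of $\Sigma$ is joined to $\mathcal N$ by a directed path inside $\Sigma$. So $\Sigma$ is quasiconvex, with a constant independent of $m$ and $R$. The function $c$ extends to a locally constant function on $\partial G\setminus\Lambda$. Property (i) follows by taking limits of directed paths, since $\ell_0$, read upwards, is itself directed.

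For (ii), take a ray from $\ell_0$ to a point of $\Lambda^+\cap\Lambda^-$ other than $s^{\pm\infty}$. It stays uniformly close to both $\Sigma^+$ and $\Sigma^-$. Where it is at distance $m/2$ from $\ell_0$, we find uniformly close vertices over $K^+$ and $K^-$. For large $m$ this contradicts Lemma 5.5.

For (iii), fix a vertex over a point of $L\cap d^+$. That point has positive distance from $p$ and from the set of cut points. So the flow line of the vertex moves arbitrarily far from $\mathcal N$ and from the supports of $\omega_0^\pm$. For large $m$, it gets far from $\Sigma^\pm$ while still within $m/2$ of $\ell_0$, and by quasiconvexity it never returns. At its endpoint $(c^+,c^-)=(1,0)$. The same argument with $d^-$ gives $(0,1)$. ∎

*Proof of Theorem 1.3.* Take $R$ as in Proposition 6.3, and then $\mathcal L$ and $\phi'$ as in Proposition 6.2. By (F3), Section 3 applies to $\phi'$. Let $T'$ be its attracting tree and $\iota'$ its boundary map.

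By (i), the set $\iota'(T')$ meets $\Lambda^+\cup\Lambda^-$ at most in $s^{+\infty}$. It is dense, so by (iii) the function $(c^+,c^-)\circ\iota'$ takes the values $(1,0)$ and $(0,1)$. This function is constant on every arc whose image avoids $s^{+\infty}$. Hence there is a point $p'\in T'$ with $\iota'(p')=s^{+\infty}$, and there are directions $d,d'$ at $p'$ on which the values are $(1,0)$ and $(0,1)$.

Suppose the turn $\{d,d'\}$ is taken by an edge $e$. Choose a regular line through $e$ that does not lie over $p'$. Let $\gamma$ preserve it, with $\phi'(\gamma)>0$. For $n\ge0$, the arc $\gamma^{-n}I(e)$ contains $I(e)$, so it has one end in $d$ and the other in $d'$. The $\iota'$-images of both ends converge to $\gamma^{-\infty}$.

Thus neither $c^+$ nor $c^-$ is constant near $\gamma^{-\infty}$. By (ii), the elements $\gamma$ and $s$ have the same fixed points in $\partial G$. Since $\gamma^{+\infty}\in\iota'(T')$, it equals $s^{+\infty}$. So the line lies over $p'$, a contradiction. The turn $\{d,d'\}$ is therefore untaken. ∎

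*Proof of Theorem 1.1.* Combine Lemma 2.1, Theorem 1.3, (F3) and Theorem 4.1. ∎

## 7. Applications to one-relator groups and one-relation monoids

**Proposition 7.1.** *Let $P$ be a torsion-free, non-free, two-generator one-relator group that is hyperbolic and virtually compact special. Then $P$ contains a finitely generated submonoid in which membership is undecidable.*

*Proof.* The group $P$ has cohomological dimension two and maps onto $\mathbb Z$. It is coherent [JL], and $b_1^{(2)}(P)=0$ [DL]. By (F2), a finite index subgroup has a fibration. Its kernel is free, and it is non-trivial because $P$ is not cyclic. Apply Theorem 1.1. ∎

By [Wi, Ag], the last two hypotheses hold whenever the relator satisfies $C'(1/6)$. Theorem 1.1 also applies directly to many one-relator groups. One example is
$$\langle a,b,t\mid t^{-1}at=ab,\ t^{-1}bt=ba\rangle,$$
which is hyperbolic [Mu2] and has a one-relator presentation once $b$ is eliminated. These cases do not need the preprints used next.

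*Proof of Corollary 1.2.* One-relator groups without Baumslag–Solitar subgroups are hyperbolic [O1], and hyperbolic one-relator groups are virtually compact special [O2]. So part 1 follows from Proposition 7.1.

If a hyperbolic one-relator group is not locally quasiconvex, then its relator has primitivity rank two [Li]. The group is then torsion-free, and it has a non-free two-generator one-relator subgroup [LW]. Part 1 applies to this subgroup. ∎

A subspecial one-relation monoid contains an associated positive one-relator group as a maximal subgroup (see [FGN, §5]). We obtain the following contribution to the classification problem posed there.

**Corollary 7.2.** *If the positive one-relator group associated with a subspecial one-relation monoid is hyperbolic but not locally quasiconvex, then the monoid has undecidable submonoid membership problem.*
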